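\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\VMO}{\mathrm{VMO}_{\mathrm{loc}}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sgn}

\title{Short-time heat kernel asymptotics for nonsymmetric operators in divergence form}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We settle whether Varadhan's formula
\[
 \lim_{t\to0}4t\log p_t(x,y)=-d(x,y)^2
\]
extends to uniformly elliptic operators $\dv(A\nabla)$ with measurable, nonsymmetric coefficients. It does if the antisymmetric part of $A$ has locally vanishing mean oscillation, whatever the symmetric part. It fails in general, in every dimension at least two. For $A=I+K$ with $K$ a generic antisymmetric field of norm at most $\kappa$, the limit exists at no pair $x\ne y$. Moreover, every continuous reversible Finsler metric between $(1+\kappa^2)^{-1/2}|v|$ and $|v|$ is obtained along some sequence of times, and these two bounds are optimal. For shear flows we show that vanishing mean oscillation is also necessary.
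\end{abstract}

\noindent\textbf{Keywords}: Varadhan's formula, Heat kernel, Large deviations, Divergence-free drift, Finsler metric

\section{Introduction}

This paper deals with the heat kernel $p_t(x,y)$ of a uniformly elliptic operator $L=\dv(A\nabla)$ on $\R^d$ as $t\to0$. Varadhan \cite{Var} proved, for operators with H\"older continuous coefficients, that
\begin{equation}\label{varadhan}
 \lim_{t\to0}4t\log p_t(x,y)=-d(x,y)^2 ,
\end{equation}
where $d$ is the Riemannian distance attached to the coefficients. For symmetric $A$, regularity is now known to be irrelevant. Davies \cite{Dav} obtained the sharp upper bound for measurable coefficients, Norris and Stroock \cite{NS} studied two-sided bounds, and Norris \cite{Nor} proved \eqref{varadhan} for every symmetric, measurable, uniformly elliptic $A$. Integrated versions hold for degenerate operators \cite{ERS} and for general symmetric local Dirichlet forms \cite{HR}. Hino and Matsuura \cite{HM} allowed nonsymmetric perturbations of lower order.

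Write $A=S+K$, with $S$ symmetric and $K$ antisymmetric. The term $\dv(K\nabla)$ is transport by a divergence-free drift with bounded stream matrix $K$. For smooth $K$ it is of lower order and does not affect \eqref{varadhan}. For measurable $K$ it is of the same order as $\dv(S\nabla)$. The Harnack inequality and the two-sided Gaussian bounds hold without symmetry \cite{AS,Aro}, so it is natural to ask whether Norris's theorem does too. To our knowledge this has remained open, both for the distance of $S$ and for any other distance.

We answer this question. Let $d_M$ denote the intrinsic distance of a symmetric matrix field $M$. We first prove that, for every bounded antisymmetric $K_1$ of locally vanishing mean oscillation,
\begin{equation}\label{intro}
 -d_S(x,y)^2\le\liminf_{t\to0}4t\log p_t(x,y)
 \le\limsup_{t\to0}4t\log p_t(x,y)\le-d_M(x,y)^2 ,
\end{equation}
where $M=S+(K-K_1)^*S^{-1}(K-K_1)$. In particular, \eqref{varadhan} holds with $d=d_S$ whenever $K$ has locally vanishing mean oscillation. Norris's theorem on $\R^d$ is the case $K=0$.

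We then show that the gap in \eqref{intro} is real. Let $S=I$ and $|K|\le\kappa$. For a generic $K$, in the sense of Baire, the limit points of $-4t\log p_t(x,y)$ fill the whole interval
\[
 \big[\,(1+\kappa^2)^{-1}|x-y|^2,\ |x-y|^2\,\big]
\]
for all $x$ and $y$. In fact the kernel of this one operator recovers every continuous reversible Finsler metric between the two extremes along some sequence of times. Thus no choice of distance restores \eqref{varadhan}, however small $\kappa>0$ is.

The lower bounds come from a variational inequality (Lemma~\ref{var}). It bounds $\log p_t$ from below by minus the cost of steering a prescribed density from $x$ to $y$. It is an analytic counterpart of one half of the Bou\'e--Dupuis formula \cite{BD}, and is proved with Moser's logarithmic test function \cite{Mos}. A density of fixed width does not feel $K$, and gives the left side of \eqref{intro}. A density of width $t$, riding along a jump of $K$, travels more cheaply. The upper bound uses Davies' exponential weights \cite{Dav}, where the case $K_1=0$ is standard, together with the Jacobian structure of the antisymmetric term. The relation of that structure to mean oscillation goes back to \cite{CLMS,MV}.

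The matrix $S+K^*S^{-1}K$ and the extremal role of shear flows are familiar from the theory of effective diffusivity \cite{AM,FP,Nor2}, which concerns large times. The approximation of a Finsler metric by a network of fast channels is in the spirit of \cite{BBF}.

The paper is arranged as follows. Section~\ref{prelim} collects the known facts that we use. In Section~\ref{bounds} we prove \eqref{intro}. Section~\ref{generic} treats generic operators and derives the optimal constant in the Gaussian upper bound. In Section~\ref{shear} we characterize the shear flows for which \eqref{varadhan} holds.

Throughout, $d\ge2$, and $B_r$ is the closed ball of radius $r$ about the origin. For a matrix $M$, we write $M^*$ for its transpose and $|M|$ for its operator norm, and we put $|\xi|_M^2=M\xi\cdot\xi$. For orthonormal vectors $e,n$, the antisymmetric matrix $e\wedge n$ is defined by
\[
 (e\wedge n)\xi=(n\cdot\xi)e-(e\cdot\xi)n .
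\]
It has norm one. The letter $C$ denotes constants depending only on the dimension, the ellipticity constants and the supremum norms of the coefficients.

\section{Heat kernels and intrinsic distances}\label{prelim}

\subsection{The heat kernel}

Let $A=S+K$ be a bounded measurable field of real $d\times d$ matrices on $\R^d$, with $S^*=S$, $K^*=-K$ and $S\ge\lambda I$ for some $\lambda>0$. By a \emph{positive solution} we mean a positive, continuous, local weak solution of
\[
 \partial_su=\dv(A\nabla u)\quad\text{on }(0,\infty)\times\R^d .
\]
We index the heat kernel so that $(t,y)\mapsto p_t(x,y)$ is the solution with initial value $\delta_x$. The semigroup on $L^2$ is then $P_tg=\int g(x)p_t(x,\cdot)\,dx$.

The following facts do not require symmetry; see \cite{Mos,AS,Aro}. The kernel satisfies the Chapman--Kolmogorov equation and
\begin{equation}\label{aronson}
 C^{-1}t^{-d/2}e^{-C|x-y|^2/t}\le p_t(x,y)\le Ct^{-d/2}e^{-|x-y|^2/(Ct)} .
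\end{equation}
For fixed $t$ it is H\"older continuous in $(x,y)$, with bounds depending only on $t$, $d$, $\lambda$ and $\|A\|_\infty$. Every positive solution satisfies
\begin{equation}\label{harnack}
 \log u(s+\tau,y)\ge\log u(s,x)-C\Big(1+\frac{|x-y|^2}{\tau}+\frac{\tau}{s}\Big),
 \qquad s,\tau>0 .
\end{equation}

\begin{lem}\label{stable}
Let $K_m$ be uniformly bounded antisymmetric fields with $K_m\to K$ in $L^1_{\mathrm{loc}}$. Then, for each $t>0$, the kernels of $S+K_m$ converge to that of $S+K$ locally uniformly in $(x,y)$.
\end{lem}

\begin{proof}
Let $u_m$ and $u$ be the solutions with the same initial value $g\in L^2$. Testing the difference of the equations with $u_m-u$ gives
\[
 \|u_m(t)-u(t)\|_2^2\le C\int_0^t\|(K_m-K)\nabla u(s)\|_2^2\,ds .
\]
The right side tends to zero by dominated convergence. The kernels are uniformly bounded and equicontinuous, and the last display identifies each of their limit points.
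\end{proof}

\subsection{Distances and mean oscillation}

Let $M$ be a bounded, measurable, uniformly positive symmetric matrix field. A Lipschitz function $\psi$ is called \emph{$M$-admissible} if $|\nabla\psi|_M\le1$ a.e. The intrinsic distance of $M$ is
\[
 d_M(x,y)=\sup\{\psi(y)-\psi(x):\psi\text{ is $M$-admissible}\}.
\]
The maximum and the minimum of two admissible functions are admissible.

For a bounded measurable function $g$ and a ball $B$, let $g_B$ be the mean of $g$ on $B$. Put
\[
 \omega_R(g;r)=\sup\Big\{\frac1{|B|}\int_B|g-g_B|:\ B\text{ has radius $r$ and meets }B_R\Big\}.
\]
We write $g\in\VMO$ if $\omega_R(g;r)\to0$ as $r\to0$, for every $R$. Bounded continuous functions belong to $\VMO$.

\section{Short-time bounds for nonsymmetric operators}\label{bounds}

\begin{thm}\label{main1}
Suppose that $K=K_1+K_2$, where $K_1,K_2$ are bounded and antisymmetric and $K_1\in\VMO$. Put $M=S+K_2^*S^{-1}K_2$. Then
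\[
 -d_S(x,y)^2-o(1)\le4t\log p_t(x,y)\le-d_M(x,y)^2+o(1)
\]
as $t\to0$, locally uniformly in $(x,y)$. In particular, if $K\in\VMO$, then \eqref{varadhan} holds locally uniformly with $d=d_S$.
\end{thm}

The choice $K_1=0$ is always allowed. The theorem follows from Propositions~\ref{lower}, \ref{QdS} and \ref{upper}.

\subsection{A variational inequality}

A \emph{profile} is a compactly supported Lipschitz function $\vp$ with $\|\vp\|_2=1$. For $x,v\in\R^d$ and $\tau>0$, define
\begin{equation}\label{cost}
 E_\tau(x,v,\vp)=\int_0^1\!\!\int_{\R^d}
 \big|\vp(z)v-2\tau A^*\nabla\vp(z)\big|_{S^{-1}}^2\,dz\,d\sigma ,
\end{equation}
where $A$ and $S$ are evaluated at $x+\sigma v+z$.

\begin{lem}\label{var}
Let $0<\delta<1/4$, and let $\vp$ be a profile supported in $B_\delta$. Let $s,\tau>0$ and $\tau'=(1-2\delta)\tau$. Then every positive solution satisfies
\[
 \log u(s+\tau,x+v)\ge\log u(s,x)-\frac{E_{\tau'}(x,v,\vp)}{4\tau'}
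 -C\Big(1+\frac\delta\tau+\frac\tau s\Big).
\]
\end{lem}

\begin{proof}
Since $u$ is locally bounded away from zero, $w=\log u$ is a weak solution of
\[
 \partial_sw=\dv(A\nabla w)+|\nabla w|_S^2 .
\]
Put $s_1=s+\delta\tau$ and $s_2=s_1+\tau'$. For $s_1\le r\le s_2$, let
\[
 \vp_r(z)=\vp\big(z-x-(r-s_1)v/\tau'\big).
\]
We test the equation with $\vp_r^2$, which is Lipschitz in $(r,z)$ and compactly supported in $z$. Since $\partial_r\vp_r^2=-(v/\tau')\cdot\nabla\vp_r^2$, we obtain
\begin{align*}
 \Big[\int\vp_r^2\,w(r)\,dz\Big]_{r=s_1}^{r=s_2}
 &=\int_{s_1}^{s_2}\!\!\int\Big\{\vp_r\nabla w\cdot\Big(\frac{\vp_rv}{\tau'}-2A^*\nabla\vp_r\Big)
   +|\vp_r\nabla w|_S^2\Big\}\,dz\,dr\\
 &\ge-\frac14\int_{s_1}^{s_2}\!\!\int\Big|\frac{\vp_rv}{\tau'}-2A^*\nabla\vp_r\Big|_{S^{-1}}^2dz\,dr
 =-\frac{E_{\tau'}(x,v,\vp)}{4\tau'} .
\end{align*}
The probability densities $\vp_{s_1}^2$ and $\vp_{s_2}^2$ are supported within distance $\delta$ of $x$ and of $x+v$, respectively. Apply \eqref{harnack} on the time intervals $[s,s_1]$ and $[s_2,s+\tau]$, both of length $\delta\tau$, and integrate against these densities. This gives the claim.
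\end{proof}

\subsection{Proof of the lower bound}

Let $Q(x,y)$ be the infimum of the numbers $q>0$ with the following property. For every $\ve>0$ there is $\tau_0>0$ such that all positive solutions satisfy
\begin{equation}\label{defQ}
 \log u(s+\tau,y)\ge\log u(s,x)-\frac{q^2+\ve}{4\tau}
 \qquad(0<\tau<\tau_0,\ s\ge\ve\tau).
\end{equation}
The function $Q$ need not be symmetric.

\begin{lem}\label{Qprop}
\textup{(i)} We have $Q(x,y)\le C|x-y|$ and $Q(x,z)\le Q(x,y)+Q(y,z)$.

\textup{(ii)} Let $0<\delta<1/4$, and let $(\vp_\tau)_{\tau>0}$ be profiles supported in $B_\delta$. Then
\[
 Q(x,x+v)^2\le\frac1{1-2\delta}\limsup_{\tau\to0}E_\tau(x,v,\vp_\tau)+C\delta .
\]
\end{lem}

\begin{proof}
The first bound in (i) follows from \eqref{harnack}, and (ii) follows from Lemma~\ref{var}. In both cases the term $C(1+\tau/s)\le C(1+1/\ve)$ is $o(1/\tau)$.

For the triangle inequality, take $q_1>Q(x,y)$ and $q_2>Q(y,z)$. Apply \eqref{defQ} on consecutive time intervals of lengths $\tau_i=\tau q_i/(q_1+q_2)$, with a sufficiently small $\ve'\le\ve$. It remains to note that $q_1^2/\tau_1+q_2^2/\tau_2=(q_1+q_2)^2/\tau$.
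\end{proof}

\begin{prop}\label{lower}
As $t\to0$, we have $4t\log p_t(x,y)\ge-Q(x,y)^2-o(1)$, locally uniformly in $(x,y)$.
\end{prop}

\begin{proof}
Fix $R>0$ and $0<\eta<1/4$, and take a finite $\eta$-net in $B_R$. Given $x,y\in B_R$, choose net points $x',y'$ within distance $\eta$ of them. Let $u(s,z)=p_s(x,z)$. By \eqref{aronson}, $\log u(\eta t,x)\ge-C$ for $t\le1$.

Now move along the points
\[
 (\eta t,x),\quad(2\eta t,x'),\quad((1-\eta)t,y'),\quad(t,y).
\]
Use \eqref{harnack} for the first and last steps, and \eqref{defQ} with $\ve=\eta$ for the middle one. Only finitely many pairs $(x',y')$ occur. Hence, for all small $t$ and all $x,y\in B_R$,
\[
 4t\log p_t(x,y)\ge-\frac{(Q(x',y')+\eta)^2+\eta}{1-3\eta}-C\eta-Ct .
\]
Since $Q(x',y')\le Q(x,y)+C\eta$, the assertion follows on letting $\eta\to0$.
\end{proof}

\begin{prop}\label{QdS}
We have $Q\le d_S$.
\end{prop}

\begin{proof}
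Suppose that $z+\sigma v$ is a Lebesgue point of $S^{-1}$ for a.e.\ $\sigma\in[0,1]$. Fix a profile $\vp$ supported in $B_1$, and apply Lemma~\ref{Qprop}(ii) with $\vp_\tau=\delta^{-d/2}\vp(\cdot/\delta)$ for all $\tau$. The term containing $\nabla\vp_\tau$ in \eqref{cost} disappears as $\tau\to0$. Letting $\delta\to0$ afterwards, we obtain by bounded convergence
\begin{equation}\label{segment}
 Q(z,z+v)^2\le\int_0^1|v|^2_{S^{-1}(z+\sigma v)}\,d\sigma .
\end{equation}

Fix $x$ and put $\psi=Q(x,\cdot)$. By Lemma~\ref{Qprop}(i), $\psi$ is Lipschitz and $\psi(x)=0$. Fix $v\in\mathbb{Q}^d\setminus\{0\}$. By the theorems of Rademacher, Fubini and Lebesgue, almost every $z$ has the following three properties:
\begin{itemize}
\item $\psi$ is differentiable at $z$;
\item almost every point of the line $z+\R v$ is a Lebesgue point of $S^{-1}$;
\item $0$ is a Lebesgue point of $\sigma\mapsto S^{-1}(z+\sigma v)$.
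\end{itemize}
At such a point, \eqref{segment} and the inequality $\psi(z+hv)-\psi(z)\le Q(z,z+hv)$ give $\nabla\psi(z)\cdot v\le|v|_{S^{-1}(z)}$. This holds for all rational $v$, so $|\nabla\psi|_S\le1$ a.e. Thus $\psi$ is $S$-admissible, and $Q(x,y)=\psi(y)-\psi(x)\le d_S(x,y)$.
\end{proof}

\subsection{Proof of the upper bound}

The next lemma shows that $K_1$ is negligible at large exponential weights.

\begin{lem}\label{vmo}
Let $\psi$ be Lipschitz and supported in $B_R$. For all $\alpha>0$ and $f\in H^1(\R^d)$,
\[
 \Big|2\alpha\int fK_1\nabla\psi\cdot\nabla f\Big|
 \le C\|\nabla\psi\|_\infty\,\omega_R(K_1;1/\alpha)^{1/(2d)}
 \big(\|\nabla f\|_2^2+\alpha^2\|f\|_2^2\big).
\]
\end{lem}

\begin{proof}
Put $r=1/\alpha$ and $\omega=\omega_R(K_1;r)$. Choose smooth functions $\chi_j$ with $\sum_j\chi_j^2=1$ and $|\nabla\chi_j|\le C/r$, supported in balls $U_j$ of radius $r$ with bounded overlap. With $f_j=\chi_jf$,
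\[
 2\int fK_1\nabla\psi\cdot\nabla f=\sum_j\int K_1\nabla\psi\cdot\nabla(f_j^2),
\]
and only balls meeting $B_R$ contribute.

If $N$ is a constant antisymmetric matrix, then $\int N\nabla\psi\cdot\nabla g=0$ for $g\in C_c^\infty$, by integration by parts. By density the same holds for compactly supported $g\in W^{1,1}$. We may therefore replace $K_1$ in the $j$th term by $K_1-(K_1)_{U_j}$.

Since $K_1$ is bounded, $\|K_1-(K_1)_{U_j}\|_{L^{2d}(U_j)}\le C\omega^{1/(2d)}r^{1/2}$. The Sobolev inequality on $U_j$ gives $\|f_j\|_{2d/(d-1)}\le Cr^{1/2}\|\nabla f_j\|_2$. By H\"older's inequality, the $j$th term is at most
\[
 C\|\nabla\psi\|_\infty\,\omega^{1/(2d)}\,r\,\|\nabla f_j\|_2^2
\]
in absolute value. Finally, $\sum_j\|\nabla f_j\|_2^2\le C(\|\nabla f\|_2^2+r^{-2}\|f\|_2^2)$.
\end{proof}

\begin{prop}\label{upper}
As $t\to0$, we have $4t\log p_t(x,y)\le-d_M(x,y)^2+o(1)$, locally uniformly in $(x,y)$.
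\end{prop}

\begin{proof}
Fix $R>0$ and $0<\ve<1/4$, and let $x,y\in B_R$. Choose an $M$-admissible $\psi$ with $\psi(x)=0$ and $\psi(y)\ge(d_M(x,y)-\ve)^+$. Since $M\ge\lambda I$, the Lipschitz constant of $\psi$ is at most $\lambda^{-1/2}$.

Take $c>0$ with $c^2M\le I$, and replace $\psi$ by
\[
 \min\big\{\psi^+,\ (cR+2R\lambda^{-1/2}-c|\cdot|)^+\big\}.
\]
This preserves admissibility and the values at $x$ and $y$. Now $\psi$ is supported in a ball that does not depend on $x$ or $y$.

For $g\in L^2$ and $\alpha>0$, put $f=e^{\alpha\psi}P_sg$. Testing the equation with $e^{2\alpha\psi}P_sg$ gives, for a.e.\ $s$,
\begin{align}
 \frac12\frac d{ds}\|f\|_2^2
 &=-\int A(\nabla f-\alpha f\nabla\psi)\cdot(\nabla f+\alpha f\nabla\psi)\notag\\
 &=-\int|\nabla f|_S^2+\alpha^2\int f^2|\nabla\psi|_S^2
   +2\alpha\int fK\nabla\psi\cdot\nabla f .\label{energy}
\end{align}
For the part $K_2$, we use
\[
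 2\alpha fK_2\nabla\psi\cdot\nabla f
 \le(1-\ve)|\nabla f|_S^2+\frac{\alpha^2}{1-\ve}f^2|K_2\nabla\psi|_{S^{-1}}^2
\]
and $|\nabla\psi|_S^2+|K_2\nabla\psi|_{S^{-1}}^2=|\nabla\psi|_M^2\le1$. By Lemma~\ref{vmo}, the part $K_1$ contributes at most $\ve\lambda\|\nabla f\|_2^2+\ve\alpha^2\|f\|_2^2$ once $\alpha\ge\alpha_0$, where $\alpha_0$ is independent of $x$ and $y$. Hence \eqref{energy} is at most $(1+3\ve)\alpha^2\|f\|_2^2$, and
\[
 \|e^{\alpha\psi}P_sg\|_2\le e^{(1+3\ve)\alpha^2s}\|e^{\alpha\psi}g\|_2,
 \qquad\alpha\ge\alpha_0 .
\]

Split the time $t$ into intervals of lengths $\ve t$, $(1-2\ve)t$ and $\ve t$. The Chapman--Kolmogorov equation, the last estimate and \eqref{aronson} yield
\begin{align*}
 e^{\alpha\psi(y)}p_t(x,y)
 &\le e^{(1+3\ve)\alpha^2t}\,\|e^{\alpha\psi}p_{\ve t}(x,\cdot)\|_2\,
   \|e^{\alpha(\psi(y)-\psi)}p_{\ve t}(\cdot,y)\|_2\\
 &\le C(\ve t)^{-d/2}e^{(1+C\ve)\alpha^2t}.
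\end{align*}
If $\psi(y)\ge\ve$, take $\alpha=\psi(y)/(2t)$, which exceeds $\alpha_0$ when $t<\ve/(2\alpha_0)$. This gives
\[
 4t\log p_t(x,y)\le-(1-C\ve)\psi(y)^2+4t\log\big(C(\ve t)^{-d/2}\big).
\]
If $\psi(y)<\ve$, then $d_M(x,y)<2\ve$, and we use $p_t\le Ct^{-d/2}$ instead. Letting $t\to0$ and then $\ve\to0$ proves the proposition.
\end{proof}

\section{The limits for a generic operator}\label{generic}

From now on $S=I$, so that $Q(x,y)\le|x-y|$ by Proposition~\ref{QdS}. Fix $\kappa>0$. Let $\calK$ be the set of measurable antisymmetric fields with $|K|\le\kappa$ a.e. We give it the topology of $L^1_{\mathrm{loc}}$, in which it is completely metrizable. The kernel of $\dv((I+K)\nabla)$ is denoted by $p^K_t$.

Let $\calF$ be the set of continuous functions $F:\R^d\times\R^d\to[0,\infty)$ such that each $F(z,\cdot)$ is a norm and
\[
 (1+\kappa^2)^{-1/2}|v|\le F(z,v)\le|v| .
\]
For $F\in\calF$, let $D_F(x,y)$ be the infimum of $\int F(\gamma,\dot\gamma)$ over polygonal paths $\gamma$ from $x$ to $y$.

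\begin{thm}\label{main2}
There is a dense $G_\delta$ subset of $\calK$ whose elements $K$ have the following property. For every $F\in\calF$ there are times $t_m\to0$ such that
\[
 -4t_m\log p^K_{t_m}(x,y)\longrightarrow D_F(x,y)^2
\]
locally uniformly in $(x,y)$.
\end{thm}

Taking $F=a|v|$ for constant $a$, and using Theorem~\ref{main1} with $K_1=0$, we obtain the following.

\begin{cor}\label{interval}
For $K$ as in Theorem~\ref{main2} and all $x,y$, the set of limit points of $-4t\log p^K_t(x,y)$ as $t\to0$ is exactly
\[
 \big[(1+\kappa^2)^{-1}|x-y|^2,\ |x-y|^2\big].
\]
\end{cor}

We start the proof of the theorem by computing the effect of one jump of $K$.

\begin{lem}\label{channel}
Let $e,n$ be orthonormal, $b\ge0$, $\ell>0$ and $x\in\R^d$. Suppose that
\[
 K(z)=b\,\sgn\big(n\cdot(z-x)\big)\,e\wedge n
\]
in a neighborhood of the segment $[x,x+\ell e]$. Then $Q(x,x+\ell e)\le\ell/\sqrt{1+b^2}$.
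\end{lem}

\begin{proof}
We may assume $b>0$. Put $\mu=b\ell/(1+b^2)$. Let $\delta$ be small, and let $\chi$ be a smooth function supported in $B_\delta$ with $\chi(0)=1$. Define
\[
 \vp_\tau(z)=c_\tau\chi(z)\exp\Big(-\frac{\mu|n\cdot z|}{2\tau}\Big),
\]
where $c_\tau$ normalizes the $L^2$ norm. Then $c_\tau^{-2}$ is of order $\tau$, and
\[
 2\tau\nabla\vp_\tau=-\mu\,\sgn(n\cdot z)\,\vp_\tau\,n+O(\tau)\quad\text{in }L^2 .
\]
On the region of integration in \eqref{cost} we have $A^*=I-b\,\sgn(n\cdot z)\,e\wedge n$. Since $(e\wedge n)n=e$, it follows that
\[
 \ell\vp_\tau e-2\tau A^*\nabla\vp_\tau
 =\big((\ell-b\mu)e+\mu\,\sgn(n\cdot z)\,n\big)\vp_\tau+O(\tau)\quad\text{in }L^2 .
\]
Therefore
\[
 \lim_{\tau\to0}E_\tau(x,\ell e,\vp_\tau)=(\ell-b\mu)^2+\mu^2=\frac{\ell^2}{1+b^2}.
\]
Apply Lemma~\ref{Qprop}(ii) and let $\delta\to0$.
\end{proof}

Next we approximate $D_F$ by a finite network. Given segments $I_1,\dots,I_N$ with unit directions $e_1,\dots,e_N$, put
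\[
 w_j=\max_{z\in I_j}F(z,e_j)\in[(1+\kappa^2)^{-1/2},1].
\]
A \emph{chain} is a finite sequence of points. A step from one endpoint of $I_j$ to the other costs $w_j|I_j|$, and any other step costs its Euclidean length.

\begin{lem}\label{network}
Let $F\in\calF$ and $R,\ve>0$. There are finitely many pairwise disjoint closed segments such that any $x,y\in B_R$ are joined by a chain of cost at most $D_F(x,y)+\ve$ that uses each segment at most once.
\end{lem}

\begin{proof}
Take a finite $\eta$-net in $B_R$. Join each pair of distinct net points by a polygonal path whose $F$-length is within $\eta$ of their $D_F$-distance. Translate the finitely many edges of these paths by small vectors, so that they lie on distinct lines. Any two edges then meet in at most one point.

Cut each edge into short closed pieces, omitting a set of small total length that contains all intersection points and separates consecutive pieces. These pieces are the $I_j$.

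The function $F$ is uniformly continuous on compact sets. So if the translations, the pieces and the omitted sets are small enough, the chain that follows a given path costs at most its $F$-length plus $\eta$. Joining $x$ and $y$ to the net and using $D_F(x,y)\le|x-y|$, we obtain the bound $D_F(x,y)+6\eta$. Take $\eta=\ve/6$.
\end{proof}

\begin{prop}\label{dense}
Let $F\in\calF$ and $R,\ve>0$. The fields $K\in\calK$ satisfying
\begin{equation}\label{approx}
 \limsup_{t\to0}\ \sup_{x,y\in B_R}\big|4t\log p^K_t(x,y)+D_F(x,y)^2\big|\le4\ve(2R+\ve)
\end{equation}
are dense in $\calK$.
\end{prop}

\begin{proof}
By mollification it suffices to approximate a continuous $K_0\in\calK$. Let $I_j=[a_j,a_j']$, $1\le j\le N$, be the segments of Lemma~\ref{network}, where $e_j$ points from $a_j$ to $a_j'$. Choose $s>0$ so that their closed $s$-neighborhoods are disjoint. Choose unit vectors $n_j\perp e_j$, and put
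\[
 b_j=\sqrt{w_j^{-2}-1}\in[0,\kappa].
\]

For $0<r<s/2$, let $T_j$ be the closed $r$-neighborhood of $I_j$. Let $g=1$ on $(0,r/2)$ and $g=-1$ elsewhere. Let $\zeta:\R^d\to[0,1]$ be continuous, equal to $0$ on each $T_j$ and to $1$ outside the $2r$-neighborhoods of the segments. Define $K=K_1+K_2$ by
\[
 K_1=\zeta K_0,\qquad
 K_2(z)=\sum_j\mathbf 1_{T_j}(z)\,b_j\,g\big(n_j\cdot(z-a_j)\big)\,e_j\wedge n_j .
\]
Then $K\in\calK$ and $K_1$ is continuous. Since $d\ge2$, we have $K\to K_0$ in $L^1_{\mathrm{loc}}$ as $r\to0$. We show that \eqref{approx} holds for all small $r$.

We first bound $Q$ from above. Lemma~\ref{channel} applies to $I_j$ in the direction $e_j$. The jump of $g$ at $r/2$ has the opposite sign, so the lemma also applies to $I_j+(r/2)n_j$ in the direction $-e_j$. Hence
\[
 Q(a_j,a_j')\le w_j|I_j|,\qquad Q(a_j',a_j)\le w_j|I_j|+r .
\]
By the triangle inequality along the chains of Lemma~\ref{network},
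\begin{equation}\label{Qup}
 Q(x,y)\le D_F(x,y)+\ve+Nr\qquad(x,y\in B_R).
\end{equation}

We next bound $d_M$ from below, where $M=I+K_2^*K_2$. We have $M\le w_j^{-2}I$ on $T_j$, and $M=I$ outside the tubes. We define a map $\pi:\R^d\to\R^d$ that collapses each tube onto its axis. If $\rho=\operatorname{dist}(z,I_j)\le s$, write $z=\bar z+\rho\nu$ with $\bar z$ the nearest point of $I_j$, and set
\[
 \pi(z)=\bar z+h(\rho)\nu,\qquad h(\rho)=\frac{s(\rho-r)^+}{s-r}.
\]
At all other points set $\pi(z)=z$.

The map $\pi$ is Lipschitz and moves no point by more than $r$. Almost everywhere, the singular values of its differential are among $1$, $h(\rho)/\rho$ and $h'(\rho)$, so they are at most $s/(s-r)$. On $T_j$, the map $\pi$ is the $1$-Lipschitz projection onto $I_j$.

The function $D_F(x,\cdot)$ is $1$-Lipschitz on $\R^d$ and $w_j$-Lipschitz along $I_j$. Consequently
\[
 \psi=(1-r/s)\,D_F\big(x,\pi(\cdot)\big)
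\]
satisfies $|\nabla\psi|\le1$ a.e., and $|\nabla\psi|\le w_j$ a.e.\ on $T_j$. It is therefore $M$-admissible, and
\begin{equation}\label{dlow}
 d_M(x,y)\ge\psi(y)-\psi(x)\ge(1-r/s)\big(D_F(x,y)-2r\big).
\end{equation}

For small $r$, \eqref{Qup} and \eqref{dlow} give $Q\le D_F+2\ve$ and $d_M\ge D_F-2\ve$ on $B_R\times B_R$. There we also have $D_F\le2R$. Now \eqref{approx} follows from Propositions~\ref{lower} and \ref{upper}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
For $F\in\calF$ and $m\in\mathbb N$, let $G(F,m)$ be the set of $K\in\calK$ for which there is $t\in(0,1/m)$ with
\[
 \max_{x,y\in B_m}\big|4t\log p^K_t(x,y)+D_F(x,y)^2\big|<\frac1m .
\]
This set is open by Lemma~\ref{stable} and the positivity of the kernel. It is dense by Proposition~\ref{dense}.

Let $\calF_0$ be a countable subset of $\calF$ that is dense for locally uniform convergence. By Baire's theorem,
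\[
 G=\bigcap_{F\in\calF_0}\ \bigcap_{m\in\mathbb N}G(F,m)
\]
is a dense $G_\delta$ set.

Locally uniform convergence in $\calF$ implies locally uniform convergence of the distances, because almost minimizing paths between points of a bounded set remain in a fixed bounded set. Given $F\in\calF$, we can thus choose $F_m\in\calF_0$ with $|D_{F_m}^2-D_F^2|<1/m$ on $B_m\times B_m$. For $K\in G$, the times $t_m$ provided by $K\in G(F_m,m)$ have the required property.
\end{proof}

\begin{rem}
Consider all real matrix fields with $A\xi\cdot\xi\ge\lambda|\xi|^2$ and $|A|\le\Lambda$, where $\Lambda>\lambda$. Since
\[
 S+K^*S^{-1}K=A^*S^{-1}A\le(\Lambda^2/\lambda)I,
\]
Davies' method gives
\[
 p_t(x,y)\le C_\beta\,t^{-d/2}e^{-|x-y|^2/(\beta t)}
\]
for every $\beta>4\Lambda^2/\lambda$. For symmetric $A$, any $\beta>4\Lambda$ suffices.

Corollary~\ref{interval}, applied after a change of time to $A=\lambda(I+K)$ with $\kappa^2=\Lambda^2/\lambda^2-1$, shows that the larger threshold is optimal. There is one operator in the class for which the bound fails with every $\beta<4\Lambda^2/\lambda$, at every pair $x\ne y$.
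\end{rem}

\section{A characterization for shear flows}\label{shear}

We finish with a class of operators for which the sufficient condition of Theorem~\ref{main1} is also necessary. In this section $e_1,e_2$ are the first two coordinate vectors.

\begin{thm}\label{main3}
Let $\beta:\R\to\R$ be bounded and measurable, and let $A(z)=I+\beta(z_2)\,e_1\wedge e_2$. Then $4t\log p_t(x,y)\to-|x-y|^2$ for all $x,y$ if and only if $\beta\in\VMO(\R)$.
\end{thm}

\begin{proof}
If $\beta\in\VMO(\R)$, then $K\in\VMO(\R^d)$, and Theorem~\ref{main1} applies.

Suppose that $\beta\notin\VMO(\R)$, and put $\kappa=\|\beta\|_\infty$. There are $\eta>0$, lengths $r_k\to0$ and points $y_k\to y_0$ such that the functions $\beta_k(y)=\beta(y_k+r_ky)$ satisfy
\[
 \int_0^1|\beta_k-\bar\beta_k|\ge\eta,\qquad\bar\beta_k=\int_0^1\beta_k .
\]

We first construct one-dimensional profiles that detect this oscillation. Let $h_k(y)=\int_0^y(\beta_k-\bar\beta_k)$ on $[0,1]$, and $h_k=0$ elsewhere. Then $|h_k|\le\kappa$ and $|h_k'|\le2\kappa$. Let $\chi_0:\R\to[0,1]$ be Lipschitz, equal to $1$ on $[0,1]$ and supported in $[-1,2]$. Put $\rho_\pm=\chi_0^2\pm h_k/(2\kappa)$. These functions are nonnegative, are at least $1/2$ on $[0,1]$, and satisfy
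\[
 \int\beta_k(\rho_+-\rho_-)'=\frac1\kappa\int_0^1(\beta_k-\bar\beta_k)^2\ge\frac{\eta^2}\kappa .
\]
Normalizing the square root of one of them, we obtain a Lipschitz function $\theta_k$ supported in $[-1,2]$ with
\[
 \|\theta_k\|_2=1,\qquad\|\theta_k'\|_2\le C,\qquad
 \Big|\int\beta_k(\theta_k^2)'\Big|\ge c:=\frac{\eta^2}{8\kappa}.
\]
After passing to a subsequence, the last integral has a fixed sign. Let $v=-e_1$ if it is positive and $v=e_1$ if it is negative. Put $x=y_0e_2$.

Fix $0<\delta<1/4$. Let $\chi$ be a profile in the $d-1$ variables other than $z_2$, supported in the ball of radius $\delta/2$. Define
\[
 \vp_k=r_k^{-1/2}\,\chi\cdot\theta_k\Big(\frac{z_2+y_0-y_k}{r_k}\Big).
\]
For large $k$ this is a profile supported in $B_\delta$. We expand the square in \eqref{cost}, using $\int\vp_k\nabla\vp_k=0$ and $e_1\cdot K\nabla\vp_k=\beta\,\partial_2\vp_k$. For $a>0$ this gives
\[
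 E_{ar_k}(x,v,\vp_k)\le1-2ac+Ca^2\big(1+r_k^2\|\nabla\chi\|_2^2\big).
\]
Hence there is $a>0$, independent of $\delta$, such that $E_{ar_k}(x,v,\vp_k)\le1-ac$ for all large $k$.

Define $t_k$ by $(1-2\delta)(1-\delta)t_k=ar_k$. Apply Lemma~\ref{var} to $u(s,z)=p_s(x,z)$, with $s=\delta t_k$ and $\tau=(1-\delta)t_k$. Together with \eqref{aronson}, this yields
\[
 \limsup_{t\to0}4t\log p_t(x,x+v)\ge-\frac{1-ac}{(1-2\delta)(1-\delta)}-C\delta .
\]
For small $\delta$ the right side is larger than $-1=-|v|^2$.
\end{proof}

\begin{rem}
When the limit exists, it need not be symmetric. Take $\beta=\kappa\,\sgn$. Lemma~\ref{channel} and Propositions~\ref{lower} and \ref{upper} give
\[
 \lim_{t\to0}4t\log p_t(0,e_1)=-\frac1{1+\kappa^2}.
\]
For the opposite direction, use the weight $\psi(z)=\min\{(1-z_1)^+,1\}$ in \eqref{energy}. The last term there equals $2\alpha\kappa\int_{\{z_2=0\}}f^2\,\partial_1\psi$, which is nonpositive. The rest of the proof of Proposition~\ref{upper} then applies with $\psi(e_1)=0$ and $\psi(0)=1$. Combined with the lower bound of Theorem~\ref{main1}, it gives
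\[
 \lim_{t\to0}4t\log p_t(e_1,0)=-1 .
\]
Thus the functions $D_F^2$ of Theorem~\ref{main2} are not the only possible limits. We do not attempt to list all of them as functions of $(x,y)$; their possible values at each pair of points are given by Corollary~\ref{interval}.
\end{rem}

\end{document}
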